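\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newenvironment{items}{\begin{enumerate}[label=(\roman*),itemsep=2pt]}{\end{enumerate}}
\newcommand{\cc}{\mathbb C}\newcommand{\qq}{\mathbb Q}\newcommand{\zz}{\mathbb Z}
\newcommand{\OO}{\mathscr O}\newcommand{\A}{\mathscr A}\newcommand{\M}{\mathscr M}
\newcommand{\T}{\mathscr T}\newcommand{\G}{\mathscr G}\newcommand{\Z}{\mathscr Z}
\newcommand{\U}{\mathscr U}\newcommand{\bA}{\mathbb A}\newcommand{\dd}{\mathbf d}
\newcommand{\ho}{\mathbin{\widehat\otimes}}\newcommand{\an}{\mathrm{an}}
\newcommand{\MF}{\mathrm{MF}}\newcommand{\Or}{\mathrm{Or}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Map}{Map}
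\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}

\title{Gluing Matrix Factorizations on\\ $(-1)$-Shifted Symplectic Derived Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A $(-1)$-shifted symplectic derived scheme is locally the derived critical locus of a function $f$ on a smooth variety $U$. For quasi-projective derived schemes over $\cc$, we prove that the categories of matrix factorizations $\MF(U,f)$ glue to a sheaf of $\zz/2$-graded dg categories in the analytic topology, once two obstructions with $\zz/2$ coefficients are trivialized. Gluing was known up to isotopy. We cut a formal path space down to a strictly symplectic bundle of curved $L_\infty[1]$-algebras by homotopy transfer, quantize this bundle with Kontsevich's formality morphism, and descend the result by rational homotopy theory.
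\end{abstract}

\tableofcontents

\section*{Introduction}

\subsubsection*{The gluing problem}

Moduli spaces of sheaves on Calabi--Yau threefolds and intersections of algebraic Lagrangians carry $(-1)$-shifted symplectic structures \cite{PTVV}. Let $X$ be a derived scheme with such a structure. A \emph{critical chart} of $X$ consists of a smooth quasi-projective variety $U$, a function $f$ on $U$ vanishing at its critical points, and a symplectic equivalence of the derived critical locus of $f$ with an open subscheme $X_U\subset X$. By Brav--Bussi--Joyce \cite[Theorem 5.18]{BBJ}, every point $x$ lies in a chart which is \emph{minimal} at $x$, meaning that the Hessian of $f$ vanishes there.

Given a square root of $\det\mathbb L_X$, the sheaves of vanishing cycles of the charts glue \cite{BBDJS}. This is the basis of cohomological Donaldson--Thomas theory. The corresponding problem for the categorical theory is to glue the categories $\MF(U,f)$. It goes back to Kontsevich--Soibelman \cite{KS} and, for Lagrangian intersections, to Kapustin--Rozansky \cite{KR}; see also \cite{BBDJS,Toda}. The difficulty is that a chart has many automorphisms which induce the identity on $X$. Their action on $\MF(U,f)$ must be trivialized, with all higher coherences.

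Toda \cite{Toda} constructed global categories for shifted cotangent bundles by Koszul duality. The strongest general result known to us is that of Hennion--Holstein--Robalo \cite{HHR1,HHR2}. Given orientation data with $\zz/2$ coefficients, they glue the local categories \emph{up to isotopy}, that is, after identifying equivalences which are joined by a family over the affine line. We show that in the analytic topology this identification is unnecessary.

In Section~\ref{sec:or} we attach to the tangent complex of $X$ a locally constant stack $\Or_X$ with $\pi_1=\pi_2=\zz/2$. We call its sections \emph{spin orientations}. A spin orientation is a square root of $\det\mathbb L_X$, together with a trivialization of a further class in $H^3(X^\an,\zz/2)$.

\begin{thmA}
Let $X$ be a quasi-projective $(-1)$-shifted symplectic derived scheme over $\cc$, with a spin orientation $o$. There is a sheaf $\MF(X,o)$ of $\zz/2$-graded dg categories on $X^\an$ with the following properties.
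\begin{items}
\item Each critical chart $(U,f)$ of even dimension gives a spin orientation $o_U$ of $X_U$. There is an equivalence $\MF(X,o)\simeq\MF(U,f)$ over every open subset of $X_U^\an$ on which $o\simeq o_U$ and the rational classes $\ch_{2i}(T_U)$, $i\geq1$, vanish. Such subsets cover $X_U^\an$.
\item For any finite set of such charts, the equivalences can be chosen so that the transition functors are geometric. On each stalk, they are composed of Kn\"orrer equivalences, their inverses, and pullbacks along isomorphisms of formal charts which restrict to the identity on the classical truncation of $X$.
\item Up to equivalence, $\MF(X,o)$ is independent of the auxiliary choices, in the sense of Section~\ref{sec:can}.
\end{items}
\end{thmA}

Charts of even dimension cover $X$, since a square can be added to $f$. The theorem does not contain the result of \cite{HHR2}, which holds for Deligne--Mumford stacks in the \'etale topology. Section~\ref{sec:rem} lists what remains open.

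\subsubsection*{Path spaces and homotopy transfer}

The method is adapted from Behrend--Liao--Xu \cite{BLX}. They treat a derived manifold as a bundle of curved $L_\infty[1]$-algebras, form a large bundle of this kind over a space of short paths, and reduce it by fiberwise homotopy transfer. Here the paths are infinitesimally short, and their initial points range over an affine scheme $Z$ smooth over $X$. The resulting bundle has coefficients in the de Rham algebra of $Z$, as in the $L_\infty$ spaces of Costello and Tu \cite{Cos,Tu}.

For suitable $Z$, transfer reduces it to a \emph{strict model}. This is a vector bundle $V$ with a Maurer--Cartan element
$$\Theta=\Theta_0+\Theta_1+\Theta_2+\cdots,$$
where $\Theta_j$ is a $j$-form with values in formal $j$-vector fields on $V$. In a chart, $\Theta_0$ is the Taylor series of $f$, $\Theta_1$ is a flat connection, and the other terms vanish. In general the higher terms carry the coherence data. Kontsevich's formality morphism \cite{Kon} turns $\Theta$ into a curved $A_\infty$-algebra by a finite sum.

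\begin{thmB}
A strict model of rank $r$ over $p:Z\to X$ determines a sheaf of curved $A_\infty$-algebras on $Z^\an$. Its sheaf of twisted complexes is locally equivalent to $p^*\MF(U,f)$, for critical charts $(U,f)$ of dimension $r$.
\end{thmB}

The fiberwise use of formality follows \cite{Kon,Dol}. The idea that polyvector-valued forms should deform matrix factorizations appears in \cite{KR}, for deformations of cotangent bundles.

\subsubsection*{Descent}

There is a universal strict model, over a space $Z$ whose fibers over $X$ approximate $BO$. This is a complex analogue of the twisted generating functions of \cite{ACGK}. A spin orientation replaces $BO$ by $B\mathrm{Spin}$. The remaining obstructions to descent are rational, and the Chern character of $V$ trivializes the $B\mathrm{Spin}$-fibration rationally. This yields Theorem~A.

\subsection*{Notations and conventions}

The ground field is $\cc$. A derived scheme is quasi-projective if it has a closed immersion into a smooth quasi-projective variety. Throughout, $X$ is as in Theorem~A, $X_0$ is its classical truncation, and $X^\an$ is the analytic space of $X_0$.

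Categories are $\zz/2$-graded and are taken up to Morita equivalence. Sheaves and stacks are meant in the $\infty$-categorical sense. For a chart, $\MF(U,f)$ is the sheaf on $X_U^\an$ associated to the presheaf of finite free holomorphic matrix factorizations of $f$. The results that we quote are collected in Appendix~\ref{app}.

\section{Strict models}

\subsection{Formal families}

A \textbf{test space} is an affine scheme $Z$ with a smooth morphism $p:Z\to X_0$ and a closed embedding into a smooth affine variety $N$. Let $I$ be the ideal of $Z$, let $\hat N$ be the formal completion, and let $(\Omega,d)$ be the de Rham algebra of $\hat N$. Put $R=\Omega^0$. A morphism of test spaces is an $X_0$-morphism together with an extension to the formal completions. Such extensions always exist, by formal smoothness.

Let $E=\bigoplus_{i\geq0}E^i$ be a graded $R$-module with each $E^i$ finitely generated and projective. Filter $\Omega\otimes_R\Sym_RE^\vee$ by giving $E^\vee$ weight $1$, $I$ weight $2$, and $\Omega^1$ weight $3$. Denote the filtration by $F$ and the degreewise completion by $B$.

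\begin{defn}
A \textbf{family} over $Z$ is such an algebra $B$ with a derivation $D$ of degree $1$ which extends $d$, preserves $F$, and satisfies $D^2=0$. It is \textbf{two-term} if $E=E^0\oplus E^1$. A morphism of families is a filtered $\Omega$-algebra map commuting with $D$.
\end{defn}

After a connection on $E$ is chosen, the Taylor coefficients of $D$ are the operations of a bundle of curved $L_\infty[1]$-algebras over $\Omega$. The weights are chosen so that $d$ strictly raises $F$. Hence the differential of $\mathrm{gr}\,B$ is determined by its \textbf{linear part} $\partial$, a differential on $F^1/F^2=E^\vee|_Z$. We also write $\partial$ for the dual differential on $E|_Z$.

A morphism is a \textbf{quasi-isomorphism} if its linear part is one. A morphism with invertible linear part is an isomorphism. Families pull back along morphisms of test spaces. Analytifying the quotients $B/F^j$ gives a sheaf of algebras on $Z^\an$, also denoted $B$.

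Differential forms on $B$ are taken relative to $\Omega$ and are completed. Their de Rham differential $\dd$ is $\Omega$-linear and has weight zero. The formal Poincar\'e lemma holds for $\dd$, with a homotopy preserving $F$. Let $H(B)$ be the cohomology in degree $-1$ of the complex of $\dd$-closed two-forms, with differential the Lie derivative $L_D$.

\subsection{The transfer theorem}

Let $C$ be an $R$-module in negative degrees, finitely generated and projective in each degree. Let $K_C$ be the family freely generated by $C$, so that morphisms $K_C\to B$ are $R$-linear maps $C\to F^1B$ of degree zero. Given a connection $\nabla$ on $C$, its generators are $c\in C$ and $u(c)=Dc-\nabla c$.

The following is the form of curved homotopy transfer that we need; compare \cite[Appendix B]{BLX}.

\begin{prop}\label{transfer}
\begin{items}
\item Suppose that the linear part of $K_C\to B$ is degreewise split injective. Let $\mathfrak a$ be the closed ideal generated by $C$ and $DC$. Then $B'=B/\mathfrak a$ is a family, $B\cong B'\ho K_C$ compatibly with the projections to $B'$, and $H(B)\to H(B')$ is bijective.
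\item Every quasi-isomorphism $B\to B'$ factors as
$$B\longrightarrow B\ho K_C\cong B'\ho K_{C'}\longrightarrow B'.$$
For two-term families, one can take $C=(E'^1)^\vee$ and $C'=(E^1)^\vee$.
\end{items}
\end{prop}

\begin{proof}
(i) The linear complex of $K_C$ is contractible, so it has a complementary subcomplex in $E^\vee|_Z$. Lift this complement to a projective $R$-module of generators $v$. Then $v,c,u(c)$ freely generate $B$, so $B'$ is a family.

Let $\kappa$ be the $\Omega$-linear derivation with $\kappa u(c)=c$ and $\kappa c=\kappa v=0$. The derivation $\epsilon=[D,\kappa]$ is $\Omega$-linear, commutes with $D$, and maps $B$ into $\mathfrak a$. On $\mathrm{gr}\,B$ it counts the factors $c$ and $u(c)$. By completeness it is invertible on $\mathfrak a$. Hence the dg subalgebra $\ker\epsilon$ maps isomorphically to $B'$. The resulting morphism $B'\ho K_C\to B$ has invertible linear part.

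Now take $\kappa$ to vanish on the factor $B'$. Then $\epsilon$ is the Euler derivation of $K_C$. Its Lie derivative is null-homotopic, and is invertible on the closed two-forms which restrict to zero on $B'$. This proves the claim about $H$.

(ii) Let $C$ be the negative part of $E'^\vee$, with its tautological map to $B'$. The linear part of $\pi:B\ho K_C\to B'$ is a quasi-isomorphism and is surjective in negative degrees. It is therefore surjective. Its kernel is a bounded above acyclic complex of projectives, so it has the form $C'\oplus\partial C'$. Choose a section $s$ of $\pi$ as a map of filtered graded $\Omega$-algebras. Lift $C'$ to $B\ho K_C$, and apply $1-s\pi$ to move it into $\ker\pi$. Part (i) gives the factorization. In the two-term case, $C'$ is the kernel of a map $(E^1)^\vee\oplus C\to C$ which is the identity on $C$.
\end{proof}

Consider families equipped with a class in $H$. We call two of them \textbf{equivalent} if some quasi-isomorphism matches the classes. By Proposition~\ref{transfer}, this is an equivalence relation.

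\subsection{Strict families}

A \textbf{symplectic form} on a two-term family is a $\dd$-closed, $D$-invariant two-form of degree $-1$ whose reduction modulo $F^3$ is a perfect pairing between $E^0|_Z$ and $E^1|_Z$.

\begin{defn}
A family is \textbf{strict} of rank $r$ if $E=V\oplus V^\vee[-1]$, with $V$ of rank $r$, and $D$ preserves the standard form $\omega_V=\sum\dd x^i\,\dd\xi_i$. Here $x^i$ and $\xi_i$ are dual frames of $V^\vee$ and $V$. A \textbf{strict isomorphism} is an isomorphism of families preserving the standard forms.
\end{defn}

Write $K^s$ for $K_C$ with $C$ free of rank $s$ in degree $-1$. It is strict, with $D\xi_i=x^i$, and its standard form is $L_D$-exact. We call $B\ho K^s$ a \textbf{stabilization} of $B$.

\begin{lem}\label{moser}
Let $\omega_0,\omega_1$ be symplectic forms on a two-term family $B$.
\begin{items}
\item The pair $(B,\omega_0)$ is isomorphic to a strict family with $V=E^0$.
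\item If $\omega_1-\omega_0=L_D\eta$, with $\eta\in F^3$ closed, then an automorphism of $B$ carries $\omega_1$ to $\omega_0$.
\item If $\omega_1$ and $\omega_0$ have the same class in $H(B)$, such an automorphism exists on an analytic neighborhood of any point $z\in Z$.
\end{items}
\end{lem}

\begin{proof}
All three parts use Moser's argument.

(i) Identify $E^1$ with $V^\vee$ by a lift of the pairing. Then $\omega_0-\omega_V=\dd\alpha$ with $\alpha\in F^3$. Define $\zeta_t$ by $\iota_{\zeta_t}(\omega_V+t\,\dd\alpha)=-\alpha$. It raises $F$, so its flow exists and is polynomial in $t$ modulo each $F^j$. The flow carries $\omega_0$ to $\omega_V$, and we transport $D$ along it.

(ii) Write $\eta=\dd\alpha$ with $\alpha\in F^3$. Put $\omega_t=\omega_0+tL_D\eta$, and define $\zeta_t$ by $\iota_{\zeta_t}\omega_t=\alpha$. The $\Omega$-linear derivation $[D,\zeta_t]$ commutes with $D$ and raises $F$. Moreover $L_{[D,\zeta_t]}\omega_t=\pm L_D\eta$. With the appropriate sign, its flow is the required automorphism.

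(iii) Now we only have $\alpha\in F^2$. The determinant at $z$ of the pairing defined by $\omega_t$ is a polynomial in $t$ which is nonzero at $0$ and $1$. Join $0$ to $1$ by a path in $\cc$ avoiding its roots. On a neighborhood of $z$, the form $\omega_t$ is symplectic along the whole path, and $[D,\zeta_t]$ preserves $F$. On each coherent sheaf $B/F^j$, the flow equation is a linear ordinary differential equation with holomorphic parameters. It has a unique solution over this neighborhood, and we pass to the limit in $j$.
\end{proof}

\subsection{The formal path space}

A \textbf{dg model} of $X$ is a pair $\M=(M,\A)$ with an equivalence $\Spec_M\A\simeq X$. Here $M$ is smooth and quasi-projective, and $\A=\Sym L^\vee$ is a sheaf of dg $\OO_M$-algebras, with $L=\bigoplus_{i\geq1}L^i$ of finite rank in each degree. Morphisms of dg models are required to respect the equivalences up to homotopy. The following is standard; compare \cite{CFK}.

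\begin{lem}\label{models}
There is a dg model of $X$. Any two dg models receive morphisms from a third.
\end{lem}

\begin{proof}
Let $X\to\Spec_M\mathscr B$ be a closed immersion, with $(M,\mathscr B)$ a pair of the above kind. Let $\tilde M$ be the $\mathbb G_m$-torsor of an ample line bundle, and $\tilde X$ its pullback to $X$. Finitely many affine open sets $\tilde M_s$, with $s$ a homogeneous function, cover $\tilde M$. In characteristic zero, $\tau^{\leq0}R\Gamma(\tilde X,\OO)$ is represented by an equivariant commutative dg algebra over $\Gamma(\tilde M,\mathscr B)$. Its localization at $s$ is $\OO(\tilde X_s)$.

Apply Tate's construction to this map. At each step, adjoin homogeneous generators which kill the top cohomology of the cone after inverting each $s$. The localized modules are finitely generated, so finitely many generators suffice in each degree. Descending to $M$ gives a dg model mapping to $(M,\mathscr B)$. Now take $\mathscr B=\OO_M$ for the first claim, and the product of two dg models for the second.
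\end{proof}

Let $Z$ be a test space. The \textbf{formal path space} $P\M$ is the completion of $\Omega_N\boxtimes\A$ along $Z\subset N\times M$, with the total differential.

To see that it is a family, extend $Z\to M$ to $\rho:\hat N\to M$. As $Z$ is affine, a formal exponential map identifies the completion of $N\times M$ with the formal neighborhood of the zero section in $\rho^*T_M$. Over it, the pullback of $L$ is isomorphic to that of $\rho^*L$. Thus $E=\rho^*(T_M\oplus L)$. The differential preserves $F$ because the curvature of $\M$ vanishes on $X_0$. The linear complex is $p^*\mathbb L_X$.

By the formal Poincar\'e lemma, the complex of closed two-forms on a family is quasi-isomorphic to the product total complex of forms of degree at least two. The latter is the complex used in \cite{PTVV}. For affine open sets $Z'\to M'$, the map $\A(M')\to P\M|_{Z'}$ induces a map of these total complexes. Both sides satisfy Zariski descent. For the target, this holds because it is complete and its graded pieces are complexes of coherent sheaves. So the symplectic structure of $X$ gives a class in $H(P\M)$, natural in $Z$ and $\M$. By Lemma~\ref{models}, the equivalence class of $P\M$ does not depend on $\M$.

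\begin{defn}
A \textbf{strict model} over $Z$ is a strict family which, with the class of its standard form, is equivalent to $P\M$.
\end{defn}

\begin{ex}\label{chart}
A chart $(U,f)$ gives the dg model $(U,\Lambda T_U,\iota_{df})$ of $X_U$. For $Z$ lying over $X_U$, denote its formal path space by $B_U$. A formal exponential map and its cotangent lift make $B_U$ a strict model, with $V=\rho^*T_U$. Adding $s$ squares to $f$ replaces $B_U$ by $B_U\ho K^s$.
\end{ex}

\begin{prop}\label{local}
Near any point $z\in Z^\an$, a strict model $B$ is strictly isomorphic to the family of a chart.
\end{prop}

\begin{proof}
Let $s$ be the rank of $\partial$ at $z$. After shrinking $Z$, Proposition~\ref{transfer} gives $B\cong B'\ho K^s$, where the linear part of $B'$ vanishes at $z$. Choose a chart $(U,f)$ minimal at $p(z)$, and a quasi-isomorphism $B_U\to B$ matching the classes. The linear part of $B_U\to B'$ is invertible at $z$, hence near $z$. Therefore $B\cong B_U\ho K^s$ near $z$. The two standard forms have the same class, since this can be checked on $B'$. Apply Lemma~\ref{moser}(iii).
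\end{proof}

\section{The category of a strict model}

In this section we prove Theorem~B. We work on $Z^\an$.

\subsection{Potentials}

In a frame of $V$, a strict family is the algebra of forms with values in formal polyvector fields on $\cc^r$. The Poisson bracket of $\omega_V$ is the Schouten bracket. An element of degree zero is a finite sum
$$\Theta=\sum_j\Theta_j,\qquad\Theta_j\in\Omega^j\ho\widehat{\Sym}\,V^\vee\otimes\Lambda^jV.$$
We call $\Theta$ a \textbf{potential} if
$$D=d+\{\Theta,\cdot\},\qquad d\Theta+\tfrac12\{\Theta,\Theta\}=0,$$
and the function $\Theta\bmod F^1$ vanishes at all points of $Z$. Two potentials differ by a closed element of $R$ vanishing at these points, so a potential is unique.

\begin{lem}\label{potential}
\begin{items}
\item Let $\psi$ be an algebraic strict isomorphism, or a germ of an analytic one. Then $\psi$ is the composite of an isomorphism of the bundles $V$ with $\exp\{h,\cdot\}$, for some $h\in F^3$ of degree $-1$.
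\item A strict model has a potential in every local frame.
\end{items}
\end{lem}

\begin{proof}
(i) The linear part of $\psi$ preserves the standard pairing, so it comes from an isomorphism of the bundles $V|_Z$. Lift this isomorphism to $R$, and compose $\psi$ with the inverse of the lift. The result is the identity on $\mathrm{gr}\,B$. Its logarithm is a symplectic vector field which raises $F$. It is Hamiltonian by the formal Poincar\'e lemma.

(ii) The family $B_U$ has the potential $f+A$, where $d+A$ is the flat connection induced by the de Rham differential of $N$. A change of frame $g$ transforms a potential into $g\cdot\Theta-dg\,g^{-1}$, where matrices are viewed as linear vector fields. The flow of $h$ transforms it by the gauge equation
\begin{equation}\label{gauge}
\dot\Theta_t=-dh-\{\Theta_t,h\}.
\end{equation}
Both operations preserve the Maurer--Cartan equation and the reduction modulo $F^1$. By (i) and Proposition~\ref{local}, potentials exist locally. They agree on overlaps by uniqueness.
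\end{proof}

\subsection{Quantization}

Let $B$ be a strict model, and put $\bA=\Omega\ho\widehat{\Sym}\,V^\vee$. From now on, gradings are taken modulo $2$. In Kontsevich's grading $\Theta_j$ has degree $2j-1$, so $\Theta$ is an odd Maurer--Cartan element. Extend the formality morphism $\U$ of Section~\ref{app:k} multilinearly over $\Omega$, and put
\begin{equation}\label{quant}
m=d+\mu+\sum_{n\geq1}\frac1{n!}\,\U_n(\Theta,\ldots,\Theta),
\end{equation}
where $\mu$ is the product of $\bA$.

The term $\U_n(\Theta_{j_1},\ldots,\Theta_{j_n})$ has form degree $j=\sum j_i\leq\dim N$ and takes $j-2n+2$ arguments. Hence \emph{the sum is finite}. It defines a strictly unital curved $A_\infty$-structure on $\bA$ with finitely many nonzero operations $m_k$. By (K1) and (K2), the term $dg\,g^{-1}$ of a change of frame contributes only through $\U_1$, where it cancels the change in $d$. So $m$ is defined globally.

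\begin{prop}\label{invariance}
A strict isomorphism as in Lemma~\ref{potential}(i) induces a strictly unital isomorphism $\Phi=(\Phi_k)_{k\geq0}$ of curved $A_\infty$-algebras. Only finitely many $\Phi_k$ are nonzero. Modulo $\Omega^{\geq1}$, the component $\Phi_1$ is the algebra isomorphism induced by $\psi$, and the other components vanish.
\end{prop}

\begin{proof}
Bundle isomorphisms were treated above, so let $\psi=\exp\{h,\cdot\}$. Write $h=\sum h_j$, where $h_j$ is a $j$-form with values in $(j+1)$-vector fields. Let $\Theta_t$ solve \eqref{gauge}, and let $m_t$ be its quantization. The $L_\infty$-morphism equations give
$$\dot m_t=[\chi_t,m_t],\qquad\chi_t=\sum_{n\geq0}\frac1{n!}\,\U_{n+1}(h,\Theta_t,\ldots,\Theta_t).$$
This sum is again finite and independent of the frame. Its part of form degree zero is $h_0$, because $\U_{n+1}(h_0,\Theta_0,\ldots,\Theta_0)$ would take $1-2n$ arguments.

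The vector field $h_0$ raises $F$, so $\exp(th_0)$ is an algebra automorphism of $\bA$. After conjugating by it, we must integrate a normalized $\Omega$-multilinear cochain with values in $\Omega^{\geq1}\bA$. Any composite of more than $\dim N$ such cochains vanishes. The time-ordered exponential is therefore a finite sum of iterated integrals. These exist because the integrands are polynomial in the time variables modulo each $F^j$. The resulting $\Phi$ has the stated properties.
\end{proof}

\subsection{Twisted complexes}

A \textbf{twisted complex} over an open set is a finite-dimensional $\zz/2$-graded vector space $P$, with an odd section $\delta$ of $\bA\otimes\mathrm{End}\,P$ such that
$$\sum_km_k(\delta,\ldots,\delta)=0.$$
Morphisms are sections of $\bA\otimes\mathrm{Hom}(P,P')$, and the operations are obtained from $m$ by inserting the elements $\delta$. This gives a presheaf of uncurved $A_\infty$-categories. Let $\T(B)$ be the associated sheaf. An isomorphism $\Phi$ as above induces an equivalence of these sheaves, given on objects by $\delta\mapsto\sum\Phi_k(\delta,\ldots,\delta)$.

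For a chart, $\U_n(f+A,\ldots,f+A)=0$ when $n\geq2$, by (K2) and the count of arguments. So $\bA$ is the de Rham algebra of $N\times U$ relative to $U$, completed along $Z$, with curvature given by $f$. We fix signs so that the equation for $\delta$ reads $d_N\delta+\delta^2=f$.

\begin{prop}\label{poincare}
The map $p^{-1}\OO_U\to\bA$ induces an equivalence $p^*\MF(U,f)\simeq\T(B_U)$.
\end{prop}

\begin{proof}
We check this on the stalk at $z$. The map $Z\to(X_U)_0\times N$ is a closed immersion of schemes smooth over $(X_U)_0$. So there are holomorphic fiber coordinates $(b,w)$ for $U\times N\to U$, vanishing at $z$, in which $Z$ is given by $df=0$ and $w=0$. Thus $\bA$ is the relative de Rham algebra of the product of $\hat U$ with a ball in $b$ and a formal disc in $w$. Here $\hat U$ is the completion of $U$ along the critical locus.

Consider the contraction $(b,w)\mapsto(tb,tw)$. It gives an $\OO_{\hat U}$-linear homotopy equivalence between $\OO_{\hat U}$ and $\bA$. So matrix factorizations over $\OO_{\hat U}$ embed fully faithfully in twisted complexes.

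Pull back a twisted complex $\delta$ along the contraction, and write the result as $\delta_t+dt\,a_t$. The function $f$ does not depend on $t$, so
$$\dot\delta_t=d_Na_t+[\delta_t,a_t].$$
Solve the linear equation $\dot g_t=-a_tg_t$, $g_0=1$, modulo each $F^j$ on one fixed product neighborhood. Then $g_1$ is an isomorphism from $\delta_0$ to $\delta$, and $\delta_0$ is a matrix factorization over $\OO_{\hat U}$. Finally, passing from $U$ to $\hat U$ is an equivalence by Section~\ref{app:mf}.
\end{proof}

Propositions~\ref{local}, \ref{invariance} and \ref{poincare} prove Theorem~B.

\subsection{Functoriality}

\begin{lem}\label{natural}
Let $B$ be a strict model over $Z$.
\begin{items}
\item A morphism of test spaces $\gamma:Y\to Z$ induces an equivalence $\gamma^*\T(B)\simeq\T(\gamma^*B)$.
\item There is an equivalence $\T(B)\simeq\T(B\ho K^{2s})$.
\end{items}
\end{lem}

\begin{proof}
(i) The formulas for $m$ and $\Phi$ commute with change of $\Omega$. This gives the functor, and reduces the claim locally to $B=B_U$. That case follows from Proposition~\ref{poincare}.

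(ii) Stabilization adds to $\Theta$ a nondegenerate quadratic form $q$ in new variables. By (K3), it extends $m$ and $\Phi$ linearly over these variables, and adds $q$ to the curvature. Let $(S,\delta_S)$ be the Koszul factorization of $q$. By strict unitality,
$$(P,\delta)\longmapsto(P\otimes S,\ \delta\otimes1+1\otimes\delta_S)$$
is a functor, and it commutes with the functors induced by $\Phi$. So we may again assume that $B=B_U$. The claim is then Kn\"orrer periodicity.
\end{proof}

\begin{lem}\label{geometric}
Let $\psi:B_U\to B_{U'}$ be a germ at $z$ of a strict isomorphism. The induced equivalence of stalks is pullback along an isomorphism of germs $(\hat U',f')\to(\hat U,f)$ which restricts to the identity on $X_0$.
\end{lem}

\begin{proof}
Let $\varepsilon:\bA'\to\OO_{\hat U'}$ be restriction to $b=w=0$. It induces an inverse of the equivalence in Proposition~\ref{poincare}, and it kills $\Omega^{\geq1}$. By Proposition~\ref{invariance}, our functor is induced by the algebra map $\varepsilon\psi_0$ on $\OO_{\hat U}$, where $\psi_j$ is the part of $\psi$ of form degree $j$. This map sends $f$ to $f'$. It is the identity on $X_0$, since $\psi$ is the identity modulo $F^1$.

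For $a\in\OO_U$, the equation $D\psi(a)=0$ gives $d_N\psi_0(a)=\pm\iota_{df'}\psi_1(a)$, which vanishes at $z$. So the derivative of $\varepsilon\psi_0$ at $p(z)$ equals the derivative of $\psi_0$ along $U'$, and this is invertible.
\end{proof}

\section{The gluing theorem}

Fix $n=2\dim X_0+3$. For a test space $Y$, let $\langle Y\rangle$ be the sheaf of spaces on $X^\an$ described in Section~\ref{app:sh}. Its stalk at $x$ is the homotopy type of the fiber $Y_x$.

Let $\G$ be the stack on $X^\an$ of sheaves of categories which are locally equivalent to $\MF(U,f)$, for charts of even dimension. By Theorem~B and (S3), a strict model $B$ of even rank over $Y$ defines a map
$$g_B:\langle Y\rangle\longrightarrow\G.$$
We will obtain a global section of $\G$ from a single such map.

\subsection{The universal strict model}

By Jouanolou's device \cite{Jou}, there is an affine scheme $J$ which is a torsor under a vector bundle over $X_0$. View it as a test space. Since $\mathbb L_X$ has Tor-amplitude $[-1,0]$, the linear complex of $P\M$ over $J$ is the sum of a two-term complex and a contractible one. By Proposition~\ref{transfer}, $P\M$ is equivalent to a two-term family $B_1$. After tensoring with some $K_C$, we may assume that its module $E^1$ is free of even rank $e$. Then $E^0$ also has rank $e$.

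Choose a representative $\omega$ of the class in $H(B_1)$. Modulo $F^3$ it is a pairing of $E^0$ with $E^1$, for which $\omega(v,\partial v')$ is symmetric. At each point it pairs $\ker\partial$ perfectly with $\mathrm{coker}\,\partial$. The pairing itself need not be perfect.

Choose $k$ even and $l$ such that $k,\,l-k\geq n+4$. Let $\mathrm{Gr}$ be the affine variety of idempotent $l\times l$ matrices of rank $k$. It is homotopy equivalent to the Grassmannian, and carries a tautological bundle $W$. On $J\times\mathrm{Gr}$, extend $\partial$ by the identity of $W$ to a map $E^0\oplus W\to E^1\oplus W$, and extend $\omega$ by zero. Define
$$Z=\big\{\,b\in\Sym^2(E^1\oplus W)^\vee\ \big|\ \omega+b(\partial\,\cdot,\cdot)\text{ is a perfect pairing}\,\big\}.$$
This is the nonvanishing locus of a determinant in a vector bundle over $J\times\mathrm{Gr}$. So $Z$ is affine and smooth over $X_0$. We embed it in the product of the ambient variety of $J$ with an affine space.

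Lift $W$ and the tautological section $b$ to the formal completion. Placing $W^\vee$ in degree $-1$, view $b$ as a closed two-form of degree $-2$ with constant coefficients on $B_1\ho K_{W^\vee}$. Normalize it so that $L_Db$ reduces to $b(\partial\,\cdot,\cdot)$. Then $\omega+L_Db$ is symplectic. By Lemma~\ref{moser}(i) it gives a strict model $B_Z$ of even rank $e+k$, with $V=E^0\oplus W$.

\begin{prop}\label{universal}
Let $B$ be a strict model of even rank over a test space $Y$. If $k$ and $l-k$ are large enough, there is a morphism $\gamma:Y\to Z$ such that $\gamma^*B_Z$ is strictly isomorphic to a stabilization of $B$. In particular, $g_{B_Z}\circ\gamma\simeq g_B$.
\end{prop}

\begin{proof}
Stabilize $B$ to rank $k$, and call its bundle $V_B$. As $Y$ is affine, it lifts to $J$, and $V_B^\vee|_Y$ is a summand of $\OO_Y^l$. This gives $Y\to J\times\mathrm{Gr}$. The families $B_1$ and $B$ over $Y$ are equivalent, so Proposition~\ref{transfer}(ii) gives
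$$B_1\ho K_{W^\vee}\cong B\ho K^e.$$
Under this isomorphism the standard form of the right side becomes $\omega+L_D\eta$, with $\eta$ closed. The reduction $b$ of $\eta$ modulo $F^3$ defines a lift $\gamma:Y\to Z$. Extend it to formal completions, compatibly with the chosen morphism to $J$. Then $\eta-\gamma^*b\in F^3$, and Lemma~\ref{moser}(ii) gives the strict isomorphism. The last claim follows from Proposition~\ref{invariance} and Lemma~\ref{natural}.
\end{proof}

\subsection{Orientations}\label{sec:or}

For any strict model over $Y$, the map $\partial:V\to V^\vee$ is symmetric. Over a fiber $Y_x$, its kernel is the trivial bundle with fiber $T_xX_0$. So $Q=V/\ker\partial$ is a nondegenerate quadratic bundle on $Y_x$. Its stable class is a map $Y_x\to BO$, which is unchanged by stabilization. On $Y_x$ we have $\ch_i(V)=\ch_i(Q)$ for $i>0$.

\begin{lem}\label{BO}
For the universal model, the map $Z_x\to BO$ is $(n+4)$-connected.
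\end{lem}

\begin{proof}
Over $J_x\times\mathrm{Gr}$, the bundle $\im\partial\cong Q$ has constant rank $a+k$, for some $a\geq0$. As $J_x$ is contractible, it is topologically $\cc^a\oplus W$.

The pairing $\omega+b(\partial\,\cdot,\cdot)$ always induces the same perfect pairing of $\ker\partial$ with $\mathrm{coker}\,\partial$. So it is perfect if and only if the induced symmetric form on $\im\partial$ is nondegenerate. That form is a fixed form plus the restriction of $b$. Hence $Z_x$ is an affine bundle over the bundle of nondegenerate forms on $\im\partial$, and
$$Z_x\simeq\mathrm{Gr}\times^h_{BU(a+k)}BO(a+k).$$
Both $\mathrm{Gr}\to BU(a+k)$ and $BO(a+k)\to BO$ are $(n+4)$-connected.
\end{proof}

\begin{defn}
The \textbf{orientation stack} is the Postnikov truncation $\Or_X=\tau_{\leq2}\langle Z\rangle$. A \textbf{spin orientation} is a section of $\Or_X$.
\end{defn}

\begin{prop}
The stack $\Or_X$ is locally constant with fiber $\tau_{\leq2}BO$. Its truncation $\tau_{\leq1}\Or_X$ is the gerbe of square roots of $\det\mathbb L_X$ on $X^\an$. A square root lifts to a spin orientation if and only if a class in $H^3(X^\an,\zz/2)$ vanishes.
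\end{prop}

\begin{proof}
On a small open set $X'\subset X^\an$, choose a section of $J$ and a form $b_0$ on $E^1$ making $\omega+b_0(\partial\,\cdot,\cdot)$ perfect. Let $Z'$ be the bundle over $\mathrm{Gr}$ of nondegenerate forms $b_1$ on $W$. Sending $b_1$ to $b_0\oplus b_1$ gives a map $X'\times Z'\to Z$. On each fiber it is compatible with the maps to $BO$. So it induces an equivalence after applying $\tau_{\leq2}$, and $\Or_X$ is locally constant.

The complex $V\to V^\vee$ represents the tangent complex, so $\det V^\vee$ is a square root of $p^*\det\mathbb L_X$. This defines a map from $\langle Z\rangle$ to the gerbe of square roots. On $Z_x$ this map is $w_1(Q)$, which is an isomorphism on $\pi_1$. The last claim follows from $\pi_2BO=\zz/2$.
\end{proof}

\subsection{Descent to $X$}

Fix a spin orientation $o$, and let $\Z$ be the fiber of $\langle Z\rangle\to\Or_X$ over $o$. Let $\Pi$ be the constant sheaf on $X^\an$ with fiber $\prod_{1\leq i\leq n}K(\qq,4i)$. The classes $\ch_{2i}(V)\in H^{4i}(Z^\an,\qq)$ define a map
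$$c:\Z\longrightarrow\Pi.$$

\begin{prop}\label{descent}
Composition with $c$ is an equivalence
$$\Map(\Pi,\tau_{\leq n}\G)\longrightarrow\Map(\Z,\tau_{\leq n}\G).$$
\end{prop}

\begin{proof}
By Lemma~\ref{BO}, each stalk of $\Z$ has an $(n+4)$-connected map to $B\mathrm{Spin}$. The rational cohomology of $B\mathrm{Spin}$ is the polynomial ring on the classes $\ch_{2i}$. So on stalks $c$ is a rational homology isomorphism in degrees at most $n+2$. Hence the cone of the map of sheaves of chains $\qq[\Z]\to\qq[\Pi]$ has no homology in these degrees. For any sheaf $\pi$ of $\qq$-vector spaces on $X^\an$, applying $\mathrm{Ext}^*(\cdot,\pi)$ gives
\begin{equation}\label{cohom}
H^j(\Pi,\pi)\cong H^j(\Z,\pi),\qquad j\leq n+1.
\end{equation}

Both $\Pi$ and $\Z$ are $2$-connected. So maps from either of them to $\tau_{\leq2}\G$ are the same as sections of $\tau_{\leq2}\G$. We may therefore fix such a section, and replace $\G$ by the fiber $\G'$ over it.

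The sheaf $\G'$ is $2$-connected, so its homotopy sheaves $\pi_i$ are sheaves on $X^\an$. By (S2), they are sheaves of $\qq$-vector spaces. Each stage $\tau_{\leq i}\G'$ is the fiber of a map $\tau_{\leq i-1}\G'\to K(\pi_i,i+1)$; see \cite[\S7.2.2]{HTT}. The claim now follows from \eqref{cohom} by induction on $i\leq n$.
\end{proof}

Thus the map $\Z\to\tau_{\leq n}\G$ induced by $g_{B_Z}$ factors as $\bar g\circ c$, with $\bar g$ unique up to homotopy. Evaluate $\bar g$ on the zero section of $\Pi$. By (S1), the resulting section of $\tau_{\leq n}\G$ lifts to a section of $\G$, uniquely up to equivalence.

\begin{defn}
The sheaf of categories $\MF(X,o)$ is this section of $\G$.
\end{defn}

\subsection{Canonicality}\label{sec:can}

We prove Theorem~A(iii) in the following form. \emph{For any two sets of choices, there is an equivalence of the orientation stacks under which corresponding spin orientations give equivalent sheaves.} The formality morphism is kept fixed.

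By Proposition~\ref{universal}, any two universal models map to a third. So it is enough to consider a morphism $\gamma:Z\to Z'$ for which $\gamma^*B_{Z'}$ is strictly isomorphic to a stabilization of $B_Z$. On fibers, $\gamma$ is compatible with the maps to $BO$. By Lemma~\ref{BO}, it induces an equivalence of orientation stacks. Up to homotopy it is also compatible with the maps to $\Pi$ and to $\G$. By Proposition~\ref{descent}, the two maps $\bar g$ are homotopic, and the claim follows.

\subsection{Proof of Theorem A}

It remains to prove (i) and (ii). By Section~\ref{sec:can}, we may take $k$ and $l-k$ as large as the finitely many charts under consideration require.

\begin{proof}[Proof of (i)]
Let $Y$ be a Jouanolou torsor over $(X_U)_0$. Its fibers are contractible, so $\langle Y\rangle=X_U^\an$. Apply Proposition~\ref{universal} to the strict model $B_U$ over $Y$. This gives a section $\sigma_U$ of $\langle Z\rangle$ over $X_U^\an$. By Proposition~\ref{poincare},
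$$g_{B_Z}(\sigma_U)\simeq\MF(U,f).$$
The pullback of $\ch_{2i}(V)$ along $\sigma_U$ is $\ch_{2i}(T_U)$. Let $o_U$ be the image of $\sigma_U$ in $\Or_X$.

Let $X'$ be an open set satisfying the hypotheses. An equivalence $o_U\simeq o$ lifts $\sigma_U$ to a section of $\Z$ over $X'$, and $c(\sigma_U)$ is homotopic to zero. Applying $\bar g$, we see that $\MF(U,f)$ and $\MF(X,o)$ have homotopic images in $\tau_{\leq n}\G$ over $X'$. By (S1), this homotopy lifts to an equivalence of the two sheaves. The hypotheses hold near every point, because $\Or_X$ and $\Pi$ have connected stalks.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $x$ lie in two such open sets, for charts $U$ and $U'$. Join $\sigma_U(x)$ to $\sigma_{U'}(x)$ by a path in the connected space $\Z_x$. As $\Pi_x$ is simply connected, the image of this path is homotopic to the composite of the two null-homotopies chosen in (i). So the transition functor at $x$ is obtained by applying $g_{B_Z}$ to a path in $Z_x$. In other words, it is parallel transport for the locally constant sheaf $\T(B_Z)|_{Z_x}$.

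Cover the path by finitely many open sets as in Proposition~\ref{local}. Inside each of them, parallel transport is the identity of the category of a chart. Consecutive trivializations differ by a strict isomorphism between the families of two charts. At each end of the path, the identification in Proposition~\ref{universal} contributes a Kn\"orrer equivalence and one more such isomorphism. The claim follows from Lemma~\ref{geometric}, whose proof applies equally to composites of the isomorphisms $\Phi$ and their inverses.
\end{proof}

\subsection{Further remarks}\label{sec:rem}

The analytic topology is used to solve linear differential equations, in Lemma~\ref{moser}(iii) and Proposition~\ref{poincare}, and to descend along the fibers of $Z$. We have not proved the analogue of Theorem~A in the \'etale topology, or for stacks.

Theorem~A(ii) shows that the categories are glued by isomorphisms of stabilized charts, as the vanishing cycles are in \cite{BBDJS}. We do not prove a global comparison between periodic cyclic homology and that perverse sheaf. Nor do we compare $\Or_X$ with the orientation data of \cite{HHR2}, or decide whether the class in $H^3(X^\an,\zz/2)$ vanishes for moduli of sheaves on Calabi--Yau threefolds.

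\appendix
\section{Quoted results}\label{app}

\subsection{The formality morphism}\label{app:k}

Kontsevich \cite[\S\S6--7]{Kon} constructs an $L_\infty$-morphism $\U=(\U_n)$ from polyvector fields on $\cc[[x^1,\ldots,x^r]]$ to polydifferential Hochschild cochains. Each $\U_n$ is a sum over graphs, with weights independent of $r$. On polyvectors of degrees $j_1,\ldots,j_n$, it gives a cochain with $\sum j_i-2n+2$ arguments. We use the following properties.
\begin{enumerate}[label=(K\arabic*)]
\item The morphism is $GL_r$-equivariant, and $\U_1$ is the identity on functions and vector fields.
\item For $n\geq2$, $\U_n$ vanishes if all its inputs are vector fields, or if one input is a linear vector field.
\item The cochains are normalized. For $n\geq2$, $\U_n$ vanishes if one input is a function of variables along which no other input has a component.
\end{enumerate}
Property (K3) holds because a graph with at least two vertices, one of them isolated, has weight zero. Its weight form is pulled back from a configuration space of smaller dimension.

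\subsection{Matrix factorizations}\label{app:mf}

Let $S=\OO^\an_{U,x}$, with Jacobian ideal $\mathfrak j$, and let $\hat S$ be the stalk of the completion of $\OO_U^\an$ along the critical locus. Then $\hat S$ is a regular noetherian local ring, flat over $S$, with the same quotients by powers of $\mathfrak j$ \cite{Bin}.

The functor $\MF(S,f)\to\MF(\hat S,f)$ is a Morita equivalence. If $f=0$, then $S=\hat S$. Otherwise, it is fully faithful because $\mathfrak j$ annihilates the cohomology of morphism complexes. Its target is the singularity category of $\hat S/f$. By Orlov \cite[\S2]{Orl}, this category is generated, up to summands, by finite modules supported on the singular locus. These modules come from $S$.

Kn\"orrer periodicity \cite{Kno} states that tensoring with the Koszul factorization of $uv$ is an equivalence $\MF(S,f)\to\MF(S\{u,v\},f+uv)$. For $f=0$, it follows from the same generation statement.

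\subsection{Sheaves of categories}\label{app:sh}

We turn $A_\infty$-categories into dg categories by the functorial bar--cobar envelope. The Morita $\infty$-category of $\zz/2$-graded dg categories is compactly generated and closed symmetric monoidal.
\begin{enumerate}[label=(S\arabic*)]
\item A paracompact space of covering dimension at most $n$ has homotopy dimension at most $n$ \cite[\S\S7.2.1, 7.2.3]{HTT}. So on open subsets of $X^\an$, sections of $\tau_{\leq n}\G$ and homotopies between them lift to $\G$. On finite-dimensional analytic spaces, equivalences of sheaves of spaces or of categories are detected on stalks.
\item For $i\geq3$, the sheaf $\pi_i(\G,\mathscr C)$ is $\pi_{i-2}$ of the endomorphism spectrum of the identity functor of $\mathscr C$; compare \cite{Toe}. It is therefore a sheaf of $\cc$-vector spaces.
\item Let $p:Y\to X$ be locally a projection $X'\times\Delta\to X'$, with $\Delta$ an open ball and $X'\subset X$ open. Then $p^*$, on sheaves of spaces, has a left adjoint $p_\sharp$ which commutes with base change. Pullback along $X'\times\Delta\to X'$ is fully faithful \cite[\S3]{Vol}. We put $\langle Y\rangle=p_\sharp(*)$.
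\end{enumerate}
By compact generation, the full faithfulness in (S3) also holds for sheaves of categories. So $p^*\G$ is a full substack of the stack of sheaves of categories on $Y$. A sheaf on $Y$ which is locally pulled back from a section of $\G$ is thus the same as a map $\langle Y\rangle\to\G$.

\end{document}
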